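\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\cN{\mathcal{N}}
\def\rd{\mathrm{d}}
\DeclareMathOperator{\Id}{id}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ima}{im}
\DeclareMathOperator{\Int}{int}

\title{On the homotopy type of flexible fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 9$ we construct two $3$-connected flexible Weinstein domains of dimension $2n$ that have contactomorphic boundaries but are not homotopy equivalent. This disproves the conjecture that flexibly fillable contact manifolds have unique Liouville fillings. We also obtain contact manifolds with infinitely many homotopy types of flexible fillings, and diffeomorphic flexible fillings of one contact manifold that are not almost symplectomorphic. In particular, two questions of Eliashberg have negative answers. The examples come from a fibered Dehn twist on the complement of a hyperplane section of $\Gr(2,5)$, which we turn into contactomorphisms using Gromov's $h$-principle.
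\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A contact manifold with a sufficiently simple filling is expected to have no other Liouville fillings. Gromov \cite{Gr85} confirmed this for the standard $3$-sphere. In higher dimensions, the Eliashberg--Floer--McDuff theorem \cite{McD} determines the symplectically aspherical fillings of the standard sphere up to diffeomorphism. For subcritically fillable contact manifolds, Oancea--Viterbo \cite{OV} found homological restrictions on fillings, and Barth--Geiges--Zehmisch \cite{BGZ} proved uniqueness of the diffeomorphism type in the simply connected case.

The next class to consider consists of the boundaries of flexible Weinstein domains \cite{CE}. Lazarev \cite{Laz} showed that, when $c_1=0$, all flexible fillings of such a manifold have the same integral cohomology. For Liouville fillings with $c_1=0$, Zhou proved uniqueness of the integral cohomology and of the intersection form \cite{Z1,Zint}, and of the real cohomology ring when the boundary is simply connected of dimension $4m+1$ \cite{Zring}. Under further topological hypotheses the real homotopy type \cite{Zring} or the diffeomorphism type \cite{Laz,Z1,Zint} is also unique. These results support the conjecture, recorded in \cite[\S1]{Z1}, that a flexibly fillable contact manifold has a unique Liouville filling. Eliashberg \cite{El} asked two weaker questions: does the contact boundary of a flexible domain remember (a) the diffeomorphism type of the domain, and (b) its almost symplectic homotopy class?

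Our main theorem disproves the conjecture and gives a negative answer to (a). We write $\eta$ for the essential map $S^{m+1}\to S^m$, $m\ge3$.

\begin{theorem}\label{thm:main}
For every $n\ge 9$ there are $3$-connected flexible Weinstein domains $W$ and $W'$ of dimension $2n$, with contactomorphic boundaries, such that $\pi_{n-1}(W)\not\cong\pi_{n-1}(W')$. More precisely, with $K=S^4\vee S^{n-5}$,
$$W\simeq K\vee S^n\vee S^n,\qquad W'\simeq (K\cup_\gamma e^n)\vee S^n,$$
where $\gamma\in\pi_{n-1}(K)$ has order two. For $n\ge 11$, $\gamma$ is the composition of the Whitehead product $S^{n-2}\to K$ with $\eta$.
\end{theorem}

The same construction shows that there is no bound on the number of fillings.

\begin{theorem}\label{thm:many}
Let $n\ge 9$.
\begin{enumerate}
\item For every $N$ there is a closed $3$-connected contact manifold of dimension $2n-1$ with $N$ flexible fillings, no two of which are homotopy equivalent.
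\item There is a closed contact manifold of dimension $2n-1$, with $\pi_1=\Z$ and $c_1=0$, that has infinitely many flexible fillings, no two of which are homotopy equivalent.
\end{enumerate}
\end{theorem}

It also answers (b), even when the smooth filling is fixed.

\begin{theorem}\label{thm:formal}
For $n\ge 10$ with $n\equiv2\pmod 4$, there are two diffeomorphic $3$-connected flexible Weinstein domains of dimension $2n$ that have contactomorphic boundaries but are not almost symplectomorphic.
\end{theorem}

\begin{remark}
The class $\gamma$ has order two and is stably trivial (Proposition \ref{prop:gamma}). So $W$ and $W'$ have the same integral cohomology ring and the same stable homotopy type, and they become homotopy equivalent after inverting $2$. Thus Theorem \ref{thm:main} is consistent with the results quoted above. For odd $n$, it shows that the uniqueness of the cohomology ring in \cite{Zring} cannot be promoted to uniqueness of the homotopy type. That holomorphic curves control bordism classes in a filling, but perhaps not homotopy classes, was pointed out by Ghiggini--Niederkr\"uger--Wendl \cite{GNW}.
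\end{remark}

Contact manifolds with many Stein fillings were constructed in high dimensions by Oba \cite{Oba} and Lazarev \cite{Laz2}, but those constructions do not provide distinct flexible fillings. Our method is to cut a flexible domain along a contact hypersurface $M$ and reglue by a contactomorphism. This preserves both flexibility and the contact boundary. It changes the homotopy type if the contactomorphism takes the attaching sphere of a critical handle, null-homotopic below $M$, to a sphere that is essential below $M$.

The contactomorphism is built in two steps. The complement of a hyperplane section of $\Gr(2,5)$ is a Stein manifold homotopy equivalent to $S^4$, and it is subcritical, as in the work of Biran--Jerby \cite{BJ}. It carries a fibered Dehn twist $\tau$ in the sense of Biran and Giroux, see \cite{CDK}. We first show that $\tau$ changes a cocore disc by a nonzero unstable class in $\pi_8(S^4)$. We then show that, for a subcritical $V$ and a closed contact manifold $B$, any formally contact embedding of $B\times V$ into a contact manifold turns $\Id\times\tau$ into a contactomorphism, up to isotopy. No holomorphic curves are used.

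\begin{remark}
The bound $n\ge9$ comes from the codimension of $S^4$ in $\Gr(2,5)$. We prove nothing for $n\le 8$, nor for flexibly fillable homotopy spheres.
\end{remark}

\subsection*{Organization of the paper}
The $h$-principles we use and the regluing construction are in \S\ref{s2}. In \S\ref{s3} we compute the effect of the twist and produce contactomorphisms from it. The three theorems are proved in \S\ref{s4}.

\section{Flexible domains and \texorpdfstring{$h$}{h}-principles}\label{s2}

All contact structures are cooriented. An almost contact structure on $M$ is a cooriented hyperplane field with a conformal symplectic structure. Up to homotopy, this is the same as a complex structure on $TM\oplus\R$. A bundle monomorphism between tangent bundles of contact manifolds is \emph{isocontact} if it pulls back the cooriented contact hyperplanes, with their conformal symplectic structure, to those of the source.

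A Weinstein cobordism of dimension $2n\ge6$ is \emph{flexible} if it is a composition of elementary cobordisms in each of which the attaching spheres of the $n$-handles form a loose Legendrian link \cite[Definition 11.29]{CE}. Compositions and boundary connected sums of flexible cobordisms are flexible. Two domains are \emph{almost symplectomorphic} if some diffeomorphism identifies the homotopy classes of their compatible almost complex structures.

We use the following four results.

\begin{theorem}[{\cite[Theorem 13.1]{CE}}]\label{thm:flex}
Let $(X,J)$ be a compact almost complex cobordism of dimension $2n\ge6$ with a handle decomposition having no handles of index greater than $n$. Suppose that $\partial_-X$ is empty, or carries a contact structure with which $J$ is compatible. Then $X$ has a flexible Weinstein structure with the given handles, inducing the given contact structure on $\partial_-X$, whose compatible almost complex structures are homotopic to $J$ relative to $\partial_-X$.
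\end{theorem}

\begin{theorem}[{\cite{BEM}}]\label{thm:BEM}
Every almost contact structure on a closed manifold is homotopic to a contact structure.
\end{theorem}

\begin{theorem}[{Gromov \cite{Gr86}, see \cite[Theorem 12.3.1]{EM}}]\label{thm:gromov}
Let $N$ and $Y$ be contact manifolds, where $N$ is open and $\dim N\le\dim Y-2$. Let $e:N\to Y$ be an embedding whose differential is homotopic, through monomorphisms covering $e$, to an isocontact monomorphism. Then $e$ is isotopic to an isocontact embedding.
\end{theorem}

\begin{theorem}[{Cieliebak, see \cite[Theorem 14.16 and Proposition 11.8]{CE}}]\label{thm:split}
If a Liouville domain is Liouville homotopic to a subcritical Weinstein domain, then its completion is symplectomorphic to $\widehat F\times\C$, where $\widehat F$ is the completion of a Weinstein domain $F$.
\end{theorem}

All our fillings come from the next proposition.

\begin{proposition}\label{prop:reglue}
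Let $A$ be a flexible Weinstein domain of dimension $2n\ge6$ with contact boundary $M$. Let $D\subset A$ be a properly embedded $n$-disc with boundary $\beta$. There is a flexible Weinstein cobordism $X$ with $\partial_-X=M$, consisting of one $n$-handle attached along $\beta$, with the following properties.
\begin{enumerate}
\item For every contactomorphism $f$ of $M$, the manifold $A\cup_fX$ is a flexible filling of $\partial_+X$, homotopy equivalent to $A\cup_{f\circ\beta}e^n$.
\item The complex tangent bundle of $A\cup_{\Id}X$ is trivial on the sphere formed by $D$ and the core of the handle.
\end{enumerate}
\end{proposition}

\begin{proof}
Attach a smooth handle along $\beta$, using the framing induced by the normal bundle of $D$. The handle and a neighborhood of $D$ together form a copy of $S^n\times D^n$, which is parallelizable. On the contractible neighborhood of $D$, the almost complex structure of $A$ is homotopic to a constant one in this parallelization. So it extends over the handle, and the extension is a trivial complex bundle on $S^n\times D^n$. Theorem \ref{thm:flex} now gives $X$ and (2).

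For (1), rescale $X$ and insert a piece of the symplectization of $M$, so that the Liouville forms match along $f$. The result is a composition of flexible cobordisms, and its contact boundary is $\partial_+X$.
\end{proof}

\section{Fibered Dehn twists and contactomorphisms}\label{s3}

\subsection{An invariant of compactly supported diffeomorphisms}
Let $U$ be the interior of a compact $12$-manifold consisting of a $0$-handle and a $4$-handle. Let $\tau$ be a compactly supported diffeomorphism of $U$, and let $C$ be a collar of the end of $U$ disjoint from its support. By the Hurewicz theorem, $\pi_8(U,C)\cong H_8(U,C)\cong\Z$. A map $E:(D^8,S^7)\to(U,C)$ is a generator exactly when its intersection number with a generator of $H_4(U)$ is $\pm1$. For such a map, the discs $E$ and $\tau\circ E$ have the same boundary, so together they define a class
$$\delta(\tau)\in\pi_8(U)\cong\pi_8(S^4)\cong\Z/2\oplus\Z/2.$$
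See \cite{Toda} for the last isomorphism. Since this group has exponent two, $\delta(\tau)$ does not depend on $E$, $C$ or any orientation. It is invariant under compactly supported isotopies of $\tau$ and natural under diffeomorphisms of $U$.

\subsection{A twist on the Grassmannian}
Let $G=\Gr(2,5)$ be the Grassmannian of complex $2$-planes in $\C^5$. Let
$$L=\{u\wedge v: u,v\in\C^5\text{ orthonormal}\}\subset\Lambda^2\C^5,$$
which is a $13$-manifold and a circle bundle $\pi:L\to G$. Define
$$j(u)=(-\bar u_2,\bar u_1,-\bar u_4,\bar u_3,0),\qquad \sigma(u\wedge v)=u_1v_2-u_2v_1+u_3v_4-u_4v_3=\langle v,ju\rangle .$$
The map $j$ makes $\C^4\subset\C^5$ a quaternionic plane. Let $S\cong S^4$ be the set of quaternionic lines in $\C^4$, viewed as a submanifold of $G$, and let
$$h:S^7\to S,\qquad h(u)=\operatorname{span}(u,ju)$$
be the Hopf fibration. Let $\Sigma\subset G$ be the zero set of $\sigma$ and put $U=G\setminus\Sigma$. Over $U$ there is a unique section $s:U\to L$ on which $\sigma$ is real and positive. Note that $s(h(u))=u\wedge ju$.

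The function $\varphi=-\log|\sigma|^2$ is well defined and exhausting on $U$. It is a K\"ahler potential for the Fubini--Study form, suitably normalized. The subcriticality of $U$ is a special case of \cite[Theorem 6.A]{BJ}. We need the following more explicit statement.

\begin{proposition}\label{prop:morse}
The section $\sigma$ vanishes transversely along $\Sigma$. The function $\varphi$ is Morse--Bott, and its only critical manifold is the minimum $S$. The function $\operatorname{Re}\sigma$ on $L$ is Morse--Bott, and its only critical manifolds are the maximum $s(S)$ and the minimum $-s(S)$.
\end{proposition}

\begin{proof}
Let $P$ be a plane with orthonormal basis $u,v$. The derivative of $\sigma$ at $u\wedge v$ along the horizontal space $\operatorname{Hom}(P,P^\perp)$ is complex linear. Its components are $\sigma(w\wedge v)$ and $\sigma(u\wedge w)$ for $w\in P^\perp$, so it vanishes exactly when $jP\subset P$. In that case choose $u\in P$ outside the line $\ker j$. Then $P$ contains the nonzero orthogonal vectors $ju,j^2u\in\C^4$, so $P\in S$. Conversely, planes in $S$ are $j$-invariant, and $|\sigma|=1$ over them. This proves transversality and identifies the critical sets.

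The group $Sp(2)$ preserves $\varphi$ and is transitive on $S$, so it suffices to compute the Hessian at $\operatorname{span}(e_1,e_2)$. Nearby planes are spanned by $e_1+z_1e_3+z_2e_4+z_3e_5$ and $e_2+z_4e_3+z_5e_4+z_6e_5$, and
\begin{align*}
\varphi&=\textstyle\sum_i|z_i|^2-2\operatorname{Re}(z_1z_5-z_2z_4)+O(|z|^4)\\
&=|z_1-\bar z_5|^2+|z_2+\bar z_4|^2+|z_3|^2+|z_6|^2+O(|z|^4).
\end{align*}
The Hessian has rank $8$, as required. Finally, $\operatorname{Re}\sigma(e^{i\theta}s(P))=e^{-\varphi(P)/2}\cos\theta$, which gives the last claim.
\end{proof}

Hence $U$ is a rank $8$ vector bundle over $S$, and $\delta$ is defined on it. Also, $L$ is a union of two $9$-disc bundles, over $s(S)$ and $-s(S)$. So the pair $(L,s(U))\simeq(L,s(S))$ has relative cells in dimensions $9$ and $13$ only. It follows that
\begin{equation}\label{eqn:rel}
\pi_9(L,s(U))\cong H_9(L,s(U))\cong\Z,
\end{equation}
where the last isomorphism is the intersection number with $-s(S)$.

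By the symplectic neighborhood theorem, $\Sigma$ has a closed disc bundle neighborhood $\cN$, disjoint from $S$, on which the fiberwise rotation $\rho_\theta$ is generated by a Hamiltonian $\mu$ depending only on the radius. Choose a function $\chi(\mu)$ equal to $2\pi$ near $\Sigma$ and to $0$ near $\partial\cN$. The \emph{fibered Dehn twist} is
$$\tau(y)=\rho_{\chi(\mu(y))}(y)\quad\text{on }\cN,\qquad \tau=\Id\quad\text{elsewhere}.$$
On $\cN$ it is the time-one map of a function of $\mu$, and it is the identity near $\Sigma$ and $\partial\cN$. So it is a compactly supported symplectomorphism of $U$.

\begin{proposition}\label{prop:twist}
We have $\delta(\tau)=h\circ\eta\neq0$ in $\pi_8(U)$.
\end{proposition}

\begin{proof}
We first show that $\delta(\tau)$ generates the kernel of $s_*:\pi_8(U)\to\pi_8(L)$. This reflects the fact that $\tau$ is the monodromy of an open book on $L$, see \cite{CDK}.

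Choose a map $E_0:(D^8,S^7)\to(G\setminus\Int\cN,\partial\cN)$, transverse to $S$, with intersection number $\pm1$. Extend it radially towards $\Sigma$ to obtain a disc $E$ as in the definition of $\delta$. Pushing $E$ and $\tau\circ E$ back to $G\setminus\Int\cN$, we see that $\delta(\tau)$ is represented by the map
$$f:\partial(D^8\times[0,2\pi])\to U$$
that equals $E_0$ on both ends and $(y,\theta)\mapsto\rho_\theta(E_0(y))$ on $S^7\times[0,2\pi]$.

Let $y\in S^7$, and let $\Delta_y$ be the fiber of $\cN$ containing $E_0(y)$. Then $\pi^{-1}(\Delta_y)$ is a solid torus. Since $\sigma$ has a single transverse zero in $\Delta_y$, the two based loops
$$\theta\mapsto s\big(\rho_\theta(E_0(y))\big)\qquad\text{and}\qquad\theta\mapsto e^{\epsilon i\theta}s(E_0(y))$$
are homotopic in this solid torus, for a sign $\epsilon$ independent of $y$. Each component of the based loop space of a solid torus is contractible, so the homotopies can be chosen continuously in $y$. Glue them to the side of the map
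$$\Gamma:D^8\times[0,2\pi]\to L,\qquad \Gamma(y,\theta)=e^{\epsilon i\theta}s(E_0(y)).$$
This gives an element of $\pi_9(L,s(U))$ with boundary $s\circ f$. The homotopies lie over $\cN$, so they avoid $-s(S)$. The map $\Gamma$ meets $-s(S)$ exactly when $\theta=\pi$ and $E_0(y)\in S$. The intersection number is therefore $\pm1$, and by \eqref{eqn:rel} our element is a generator. The exact sequence of the pair shows that $\delta(\tau)$ generates $\ker s_*$.

Next, $s\circ h:S^7\to L$ lifts, by $u\mapsto(u,ju)$, to the Stiefel manifold $SU(5)/SU(3)$ of orthonormal $2$-frames. We have $\pi_8(SU(5))=0$ by Bott periodicity and $\pi_7(SU(3))=0$ by \cite{MT}. Hence $\pi_8(SU(5)/SU(3))=0$, and $h\circ\eta\in\ker s_*$. The Hopf fibration is injective on homotopy groups, so $h\circ\eta\ne0$. As $\ker s_*=\{0,\delta(\tau)\}$, the claim follows.
\end{proof}

We now put this example in split form. Let $Q=[-\frac14,\frac14]^2\subset\C$, with coordinates $(x_1,x_2)$ and Liouville form $\lambda_Q=\frac12(x_1\rd x_2-x_2\rd x_1)$.

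\begin{corollary}\label{cor:seed}
There are a $10$-dimensional Weinstein domain $F$ and a symplectomorphism $\tau$ of $V=F\times Q$, supported in the interior, with the following properties.
\begin{enumerate}
\item Smoothly, $F$ is the union of a $0$-handle and a $4$-handle $D^4\times D^6$.
\item For $a\in\Int D^4$, put $C_a=\{a\}\times D^6$ and $E_a=C_a\times Q$. Let $c:V\to S^4=D^4/\partial D^4$ be the collapse map, so that $c^{-1}(a)=E_a$. Then
$$c\circ\tau:S^8=E_a/\partial E_a\longrightarrow S^4$$
is homotopic to $\nu\circ\eta$, for a map $\nu:S^7\to S^4$ of Hopf invariant $\pm1$.
\end{enumerate}
\end{corollary}

\begin{proof}
A large sublevel set of $\varphi$ is a Liouville domain containing the support of the twist. By Proposition \ref{prop:morse}, a $C^2$-small perturbation near $S$ makes $\varphi$ a plurisubharmonic Morse function with two critical points, of indices $0$ and $4$. Since $4<6$, Theorem \ref{thm:split} identifies the completion of the sublevel set with $\widehat F\times\C$.

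The domain $F$ is homotopy equivalent to $S^4$. Its boundary is simply connected, because $F$ is Weinstein of dimension $10$. So (1) follows from Smale's theorem on minimal handle decompositions \cite{Sm}.

Conjugating the twist by the Liouville flow of $\widehat F\times\C$ is an isotopy through compactly supported symplectomorphisms, and it moves the support into $\Int V$. We may compute $\delta(\tau)$ with the disc $E_a$, on which $c$ is constant. Since $c$ is a homotopy equivalence, (2) follows from Proposition \ref{prop:twist}.
\end{proof}

\subsection{From symplectomorphisms to contactomorphisms}
The following theorem imposes only a formal condition on the ambient contact structure.

\begin{theorem}\label{thm:contacto}
Let $(F,\lambda_F)$ be a Liouville domain, and let $\tau$ be a symplectomorphism of $V=F\times Q$ supported in the interior. Let $(B,\xi_B)$ and $(M,\xi)$ be closed contact manifolds with $\dim M=\dim B+\dim V$. Let $e:B\times V\to M$ be a smooth embedding such that $e^*\xi$ and $\xi_B\oplus TV$ are homotopic as almost contact structures. Then the diffeomorphism
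$$\Phi_e=e\circ(\Id_B\times\tau)\circ e^{-1},$$
extended by the identity, is isotopic to a contactomorphism of $(M,\xi)$.
\end{theorem}

\begin{proof}
Let $\alpha$ be a contact form for $\xi_B$ and put $\lambda=\lambda_F+\lambda_Q$. Then $\alpha+\lambda$ is a contact form on $B\times V$, in the almost contact class of $\xi_B\oplus TV$. The isotopy class of $\Phi_e$ does not change if $e$ is changed by an ambient isotopy, or if $\tau$ is changed by an isotopy supported in $\Int V$.

\emph{Step 1: making $e$ a contact embedding on a smaller domain.} The submanifold $N=B\times\Int F\times\{0\}$ is an open contact submanifold of codimension two in $B\times V$. A homotopy of almost contact structures is induced by a path of automorphisms of the tangent bundle. So, by hypothesis, the differential of $e|_N$ is homotopic through monomorphisms to an isocontact one. By Theorem \ref{thm:gromov}, $e|_N$ is isotopic to an isocontact embedding.

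Let $F_1\subset\Int F$ be a smaller copy of $F$, obtained from the negative Liouville flow, and put $N_1=B\times F_1\times\{0\}$. By isotopy extension, we may assume that $e|_N$ is isocontact near the compact set $N_1$. The $Q$-factor gives an oriented trivialization of the normal bundle of $e(N_1)$. This bundle has rank two, so the trivialization is homotopic to a conformally symplectic one. For small $\varepsilon>0$, the contact neighborhood theorem \cite[Theorem 2.5.15]{Ge} gives a contact embedding
$$e':\big(B\times V_1,\ker(\alpha+\lambda)\big)\to(M,\xi),\qquad V_1=F_1\times\varepsilon Q,$$
that agrees with $e$ on $N_1$ and induces the same normal framing up to homotopy. By uniqueness of tubular neighborhoods, $e'$ is ambient isotopic to $e|_{B\times V_1}$.

\emph{Step 2: lifting $\tau$.} The negative Liouville flow of $\lambda$ preserves $V$ and eventually maps it into $\Int V_1$. Conjugating by this flow isotopes $\tau$ to a symplectomorphism $\tau_1$ supported in $\Int V_1$. By Poincar\'e duality, $H^1_c(\Int V_1)\cong H_{\dim F+1}(F_1)=0$. Hence $\tau_1^*\lambda=\lambda+\rd H$ for a function $H$ supported in $\Int V_1$. If $R^t$ denotes the Reeb flow of $\alpha$, then
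$$\Psi(b,v)=\big(R^{-H(v)}(b),\tau_1(v)\big)$$
satisfies $\Psi^*(\alpha+\lambda)=\alpha-\rd H+\lambda+\rd H=\alpha+\lambda$. Scaling $H$ to zero is an isotopy from $\Psi$ to $\Id_B\times\tau_1$, supported in $B\times\Int V_1$. Therefore $e'\circ\Psi\circ(e')^{-1}$ extends by the identity to a contactomorphism isotopic to $\Phi_e$.
\end{proof}

\section{Proof of the main theorem and applications}\label{s4}

Fix $n\ge9$, and let $F$, $V$, $\tau$ be as in Corollary \ref{cor:seed}. Put
$$p=n-9,\qquad q=n-4,\qquad B=S^p\times S^q .$$

\subsection{The domain to be reglued}
Let $F\subset F'\subset F''$ be obtained by successively adding collars, and extend the cocores $C_a$ to cocores $C'_a\subset F'$ and $C''_a\subset F''$. Let $Z=D^{2n-10}\times F''$, with the product almost complex structure $J$ and with corners rounded away from $S^{2n-11}\times F'$. Since $p+q+2=2n-11$, we can fix a chart $\R^{p+1}\times\R^{q+1}\subset S^{2n-11}$. In this chart define an embedding
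$$e:B\times F\times Q\to\partial Z,\qquad e(u,b,v,x_1,x_2)=\big((1+x_1)u,\,(1+x_2)b,\,v\big).$$

Choose $(u_0,b_0)\in B$ and three distinct points $a_0,a_1,a_2\in\Int D^4$. Write $I=[\frac12,\frac32]$, and let $D^k(2)\subset\R^k$ be the ball of radius $2$. Consider the disjoint discs
$$\Delta_1=Iu_0\times D^{q+1}(2)\times C'_{a_1},\qquad \Delta_2=D^{p+1}(2)\times Ib_0\times C'_{a_2}$$
in $\partial Z$. They have dimensions $n+4$ and $n-1$, and their boundaries are disjoint from $\Ima e$. Push their interiors into $Z$, moving only the $D^{2n-10}$ coordinate. Let $A$ be the result of removing from $Z$ thin open tubular neighborhoods of these two properly embedded discs.

Removing a boundary parallel disc is the same as attaching a trivial handle, whose cocore is the region between the disc and the boundary. Therefore
\begin{equation}\label{eqn:A}
A\cong Z\,\natural\,(S^{n-5}\times D^{n+5})\,\natural\,(S^n\times D^n)\simeq K\vee S^n .
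\end{equation}
The handles of index $4$, $n-5$ and $n$ have disjoint cocores $D_0$, $D_1$ and $D_2$. Here $D_0=D^{2n-10}\times C''_{a_0}$, and for $i=1,2$ the disc $D_i$ is the part in $A$ of the region swept out by pushing $\Delta_i$. The map $e$ takes values in $M=\partial A$, and
\begin{equation}\label{eqn:cocores}
e^{-1}(D_0)=B\times E_{a_0},\quad e^{-1}(D_1)=\{u_0\}\times S^q\times E_{a_1},\quad e^{-1}(D_2)=S^p\times\{b_0\}\times E_{a_2}.
\end{equation}
By Theorem \ref{thm:flex}, $A$ has a flexible Weinstein structure in the homotopy class of $J|_A$. Let $\xi$ be the induced contact structure on $M$.

\begin{proposition}\label{prop:formal}
There is a contact structure $\xi_B$ on $B$ such that $e^*\xi$ is homotopic to $\xi_B\oplus TV$ as an almost contact structure. Consequently, $\Phi=\Phi_e$ is isotopic to a contactomorphism of $(M,\xi)$.
\end{proposition}

\begin{proof}
The structure $\xi$ is homotopic to the almost contact structure induced by $J$. On $S^{2n-11}\times F$, the latter is the sum of the standard structure on the sphere and $TF$. The standard structure pulls back to a complex structure $J_0$ on the bundle $TB\oplus\R\oplus TQ$ over $B\times Q\simeq B$.

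We may take $J_0$ to be orthogonal. Then $J_0\partial_{x_1}$ and $\partial_{x_2}$ are two sections of the unit sphere bundle of $\partial_{x_1}^\perp$. The fibers of this bundle have dimension $\dim B+1$, so the two sections are homotopic. Lifting this homotopy to rotations fixing $\partial_{x_1}$, we deform $J_0$ to the sum of the standard structure on $TQ$ and a complex structure on $TB\oplus\R$. Theorem \ref{thm:BEM} realizes the latter by a contact structure $\xi_B$. The last assertion follows from Theorem \ref{thm:contacto}.
\end{proof}

\subsection{The action on the belt sphere}
Let $\beta=\partial D_2\subset M$. This $(n-1)$-sphere is null-homotopic in $A$. Let $r:A\to K=S^4\vee S^{n-5}$ be the Pontryagin--Thom map of $D_0$ and $D_1$, with their product framings. By \eqref{eqn:A}, $r$ is $n$-connected, and we use it to identify $\pi_{n-1}(A)$ with $\pi_{n-1}(K)$. Put
$$\gamma=[r\circ\Phi\circ\beta]\in\pi_{n-1}(K).$$
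Let $\iota_1,\iota_2$ be the inclusions of $S^4$ and $S^{n-5}$ into $K$. Their Whitehead product has degree $n-2$, and triple Whitehead products have degree at least $n+1$. So Hilton's theorem \cite{Hi} gives, for $k\le n$,
\begin{equation}\label{eqn:hilton}
\pi_k(K)=\iota_1\circ\pi_k(S^4)\ \oplus\ \iota_2\circ\pi_k(S^{n-5})\ \oplus\ [\iota_1,\iota_2]\circ\pi_k(S^{n-2}),
\end{equation}
and each of the three compositions is injective.

\begin{proposition}\label{prop:gamma}
We have $\gamma=\iota_2\circ w_2\circ\eta+[\iota_1,\iota_2]\circ\eta$ for some $w_2\in\pi_{n-2}(S^{n-5})$. In particular, $\gamma$ has order two and is stably trivial. For $n\ge11$ it equals $[\iota_1,\iota_2]\circ\eta$.
\end{proposition}

\begin{proof}
Use $a_2$ as the base point of $S^4$. Let $\kappa:S^p\times S^4\to K$ be the Pontryagin--Thom map of the disjoint framed submanifolds $S^p\times\{a_0\}$ and $\{(u_0,a_1)\}$. It sends $S^p\times\{a_2\}$ to the base point, so it descends to $S^p_+\wedge S^4$. By \eqref{eqn:cocores}, we can arrange that
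$$r(e(u,b,y))=\kappa(u,c(y))\qquad\text{for }(u,b)\in B,\ y\in V.$$
Outside $\Ima e$, the map $\Phi$ is the identity and $r$ sends $\beta$ to the base point. The part of $\beta$ in $\Ima e$ is $S^p\times\{b_0\}\times E_{a_2}$, and it lies in the disc $\Delta_2$ as the product
$$\big(S^p\times[-\tfrac14,\tfrac14]\big)\times\big([-\tfrac14,\tfrac14]\times C_{a_2}\big)\subset D^{p+1}(2)\times\big(Ib_0\times C'_{a_2}\big).$$
Let $k:S^{p+1}\to S^p_+\wedge S^1$ be the collapse map of the standard shell $S^p\times[-\frac14,\frac14]\subset\R^{p+1}$. Then $\gamma$ is the composition
$$S^{p+1}\wedge S^7\xrightarrow{\ k\wedge\Id\ }S^p_+\wedge S^1\wedge S^7\xrightarrow{\ \Id\wedge(c\circ\tau)\ }S^p_+\wedge S^4\xrightarrow{\ \kappa\ }K.$$
By Corollary \ref{cor:seed}, $c\circ\tau$ is homotopic to $\nu\circ(\Id_{S^1}\wedge\eta)$, with $\eta:S^7\to S^6$. The maps $k$ and $\eta$ act on different smash factors, so we may apply $\eta$ first. This gives
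$$\gamma=w\circ\eta,\qquad w=\kappa\circ(\Id\wedge\nu)\circ(k\wedge\Id_{S^6})\in\pi_{p+7}(K)=\pi_{n-2}(K).$$

We decompose $w$ according to \eqref{eqn:hilton}. Its projection to $S^4$ factors through a suspension of the composition of $k$ with the projection $S^p_+\wedge S^1\to S^1$. This composition is a function of the radius in $\R^{p+1}$ and lifts to $\R$. So the first component of $w$ vanishes.

The coefficient of $[\iota_1,\iota_2]$ is, up to sign, the linking number of the preimages of regular values in the two spheres of $K$. Indeed, this linking number is a homomorphism that vanishes on the first two summands of \eqref{eqn:hilton} and equals $\pm1$ on the Whitehead product. Take $\nu$ smooth with regular values $a_0,a_1$, and put $T_i=\nu^{-1}(a_i)\subset\R^7$. The two preimages under $w$ are
$$S^p\times T_0\quad\text{and}\quad\{u_0\}\times T_1\qquad\text{in }S^p\times\R^7\subset S^{p+7}.$$
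Since $\nu$ has Hopf invariant $\pm1$, the manifold $T_1$ bounds a chain in $\R^7$ with intersection number $\pm1$ with $T_0$. The copy of this chain in $\{u_0\}\times\R^7$ shows that the linking number is $\pm1$. Hence $w=\iota_2\circ w_2\pm[\iota_1,\iota_2]$.

The class $\eta$ is a suspension of order two, so composing with it is additive and gives the stated formula. By \eqref{eqn:hilton}, $\gamma\neq0$. Finally, Whitehead products suspend to zero, and $\pi_{m+4}(S^m)=0$ for $m\ge6$ \cite{Toda}. This proves the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:formal}, there is a contactomorphism $f$ of $M$ isotopic to $\Phi$. Let $X$ be the cobordism given by Proposition \ref{prop:reglue} for the disc $D_2\subset A$, and put
$$W=A\cup_{\Id}X,\qquad W'=A\cup_fX.$$
Both are flexible fillings of $\partial_+X$. The sphere $\beta$ is null-homotopic in $A$, whereas $f\circ\beta$ represents $\gamma$. With \eqref{eqn:A} and Proposition \ref{prop:gamma}, this gives the stated homotopy types. In particular, both domains are $3$-connected, and
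$$\pi_{n-1}(W)\cong\pi_{n-1}(K),\qquad\pi_{n-1}(W')\cong\pi_{n-1}(K)/\langle\gamma\rangle .$$
These groups are finitely generated. Their torsion subgroups have different orders, because $\gamma$ has order two.
\end{proof}

\subsection{Further fillings}

\begin{proof}[Proof of Theorem \ref{thm:many}]
(1) For $0\le i\le N$, take the boundary connected sum of $i$ copies of $W'$ and $N-i$ copies of $W$. These flexible domains all fill the contact connected sum of $N$ copies of $\partial_+X$, which is $3$-connected. The group $\pi_{n-1}$ of the $i$-th domain is the quotient of $\pi_{n-1}(K\vee\dots\vee K)$ by the copies of $\gamma$ in $i$ of the $N$ summands. Retracting onto the summands shows that these copies generate a subgroup of order $2^i$. So the torsion subgroups have distinct orders.

(2) We first compute $\Phi_*\beta$ in $\pi_{n-1}(M)$. Take a core $4$-sphere in $\{\mathrm{pt}\}\times F\subset M$, with $\mathrm{pt}$ outside the chart, and a meridian $(n-5)$-sphere of $\partial\Delta_1$. They define a map $K\to M\setminus\Ima e$ whose composition with $r$ is homotopic to the identity. We use it to regard $\pi_{n-1}(K)$ as a subgroup of $\pi_{n-1}(M)$, on which $\Phi$ acts trivially.

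The group $\pi_n(A,M)\cong\Z$ is generated by $D_2$, so $\beta$ generates the kernel of $\pi_{n-1}(M)\to\pi_{n-1}(A)$. Hence
\begin{equation}\label{eqn:beta}
\Phi_*\beta=\epsilon\beta+\gamma
\end{equation}
for an integer $\epsilon$. Since $\beta$ generates $H_{n-1}(M)\cong\Z$ and $H_{n-1}(K)=0$, we have $\epsilon=\pm1$.

Attach a Weinstein $1$-handle to $A$, away from $\Ima e$ and $D_2$. Call the resulting flexible domain $A^+$ and its boundary $M^+$. We continue to write $J$ for its almost complex structure and $\Phi$ for the diffeomorphism of $M^+$ defined by $e$. Let $t$ generate $\pi_1(M^+)=\pi_1(A^+)=\Z$, and put $R=\Z[t^{\pm1}]$. The map $\Phi$ fixes $t$, and \eqref{eqn:beta} still holds in $M^+$.

By \eqref{eqn:A}, we can write $A^+=A^-\natural\,(S^n\times D^n)$, with $\beta=\{\mathrm{pt}\}\times\partial D^n$. Choose an isotopy of $A^-$ that fixes the base point, drags the gluing disc once around a loop in $\partial A^-$ representing $t^{\pm1}$, and ends as the identity near that disc. Its final map extends by the identity to a diffeomorphism $\psi$ of $A^+$. For a suitable direction of the loop,
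$$\psi_*^{-1}\beta=t\beta .$$
For $k\le n-2$ we have $\pi_k(M^+)=\pi_k(A^+)=\pi_k(A^-)$, so $\psi$ acts trivially on these groups. It therefore fixes $t$ and the classes coming from $K$.

The structure $\psi^*J$ is homotopic to $J$ on $A^-$ and equal to $J$ on the other summand. The fiber $SO(2n)/U(n)$ is simply connected, so $\psi^*J$ is homotopic to $J$ on $A^+$. Thus every embedding $\psi^i\circ e$ satisfies the hypothesis of Theorem \ref{thm:contacto}, and $\Phi_i=\psi^i\Phi\psi^{-i}$ is isotopic to a contactomorphism. By \eqref{eqn:beta}, $(\Phi_i)_*\beta=\epsilon\beta+t^i\gamma$. Since $\Phi_i$ fixes $\gamma$ and $2\gamma=0$,
$$(\Phi_i\Phi)_*\beta=\beta+(1+t^i)\gamma .$$
Apply Proposition \ref{prop:reglue} to $D_2\subset A^+$ and to contactomorphisms isotopic to $\Phi_i\Phi$, for $i\ge1$. We obtain flexible fillings $W^{(i)}$ of a single contact manifold. They have $\pi_1=\Z$ and $H^2=0$, and
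$$\pi_{n-1}(W^{(i)})\cong\Pi/R(1+t^i)\gamma,\qquad\Pi=\pi_{n-1}(A^+)=\pi_{n-1}\Big(\bigvee_{m\in\Z}K\Big),$$
where $t$ shifts the wedge summands.

It remains to distinguish these modules. Every element of $\Pi$ is carried by a finite subwedge. An element with finite $t$-orbit is carried by two finite subwedges with no common summand, and retracting onto one of them shows that it is zero. Next, the retractions onto the summands, followed by the projection $\pi_{n-1}(K)\to\pi_{n-1}(S^{n-2})=\F_2$ from \eqref{eqn:hilton}, define an $R$-linear map $\ell:\Pi\to\F_2[t^{\pm1}]$ with $\ell(\gamma)=1$. Since $2\gamma=0$, we get $\Pi=R\gamma\oplus\ker\ell$ and $R\gamma\cong\F_2[t^{\pm1}]$. Therefore
$$\pi_{n-1}(W^{(i)})\cong\F_2[t^{\pm1}]/(1+t^i)\ \oplus\ \ker\ell .$$
Exactly $2^i$ elements of this module have finite orbit under the fundamental group, and this number is a homotopy invariant of $W^{(i)}$.
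\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
For $n\equiv2\pmod4$, Bott periodicity gives $\pi_n(SO(2n)/U(n))\cong\Z$ and $\pi_n(O)=0$. So the first group injects into $\pi_n(BU)$, on which $c_{n/2}$ is injective. Let $X$ and $f$ be as in the proof of Theorem \ref{thm:main}. Change the almost complex structure of $X$ on its handle by $m$ times a generator, and apply Theorem \ref{thm:flex}. This gives flexible Weinstein structures $X_m$ on the same smooth cobordism, with negative boundary $(M,\xi)$ and with $X_0=X$. Put
$$W_m=A\cup_{\Id}X_m,\qquad W'_m=A\cup_fX_m,$$
and consider
$$P=W_0\,\natural\,W'_m,\qquad P'=W'_0\,\natural\,W_m .$$
Both are flexible fillings of $\partial_+X_0\#\partial_+X_m$, and both are diffeomorphic to $W\natural W'$. We distinguish them by the set of values of $c_{n/2}$ on spherical homology classes.

The group $H_n(W_m)$ is generated by $H_n(A)$ and by the class $z$ of the sphere in Proposition \ref{prop:reglue}(2). The group $H_n(W'_m)$ is generated by $H_n(A)$ and by a class $z'$ running once over the handle. The class $c_{n/2}$ vanishes on $H_n(A)$, because $J|_A$ is restricted from $Z\simeq S^4$. By Proposition \ref{prop:reglue}(2) and the definition of $X_m$,
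$$c_{n/2}(z)=md,\qquad c_{n/2}(z')=d'+md,$$
for integers $d\ne0$ and $d'$ independent of $m$.

All of $H_n(W_m)$ is spherical. Since $\gamma$ has order two, the spherical subgroup of $H_n(W'_m)$ is generated by $H_n(A)$ and $2z'$. The spherical subgroup of a boundary connected sum is the sum of those of the summands. So the values of $c_{n/2}$ on spherical classes form the subgroup
$$2(d'+md)\Z\quad\text{for }P,\qquad 2d'\Z+md\,\Z\quad\text{for }P'.$$
If $d'=0$, these subgroups differ for every $m\neq0$. If $d'\ne0$, then for large $m$ only the second contains $2d'$. In either case $P$ and $P'$ are not almost symplectomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGZ} K.~Barth, H.~Geiges and K.~Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019).

\bibitem{BJ} P.~Biran and Y.~Jerby, \emph{The symplectic topology of projective manifolds with small dual}, Int. Math. Res. Not. (2013), arXiv:1107.0174.

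\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{CDK} R.~Chiang, F.~Ding and O.~van Koert, \emph{Open books for Boothby--Wang bundles, fibered Dehn twists and the mean Euler characteristic}, J. Symplectic Geom. 12 (2014).

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{El} Y.~Eliashberg, \emph{Weinstein manifolds revisited}, Proc. Sympos. Pure Math. 99 (2018), arXiv:1707.03442.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem{GNW} P.~Ghiggini, K.~Niederkr\"uger and C.~Wendl, \emph{Subcritical contact surgeries and the topology of symplectic fillings}, J. \'Ec. polytech. Math. 3 (2016).

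\bibitem{Gr85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Gr86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Hi} P.~J.~Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. 30 (1955).

\bibitem{Laz} O.~Lazarev, \emph{Contact manifolds with flexible fillings}, Geom. Funct. Anal. 30 (2020).

\bibitem{Laz2} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).

\bibitem{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{MT} M.~Mimura and H.~Toda, \emph{Homotopy groups of $SU(3)$, $SU(4)$ and $Sp(2)$}, J. Math. Kyoto Univ. 3 (1964).

\bibitem{OV} A.~Oancea and C.~Viterbo, \emph{On the topology of fillings of contact manifolds and applications}, Comment. Math. Helv. 87 (2012).

\bibitem{Oba} T.~Oba, \emph{Higher-dimensional contact manifolds with infinitely many Stein fillings}, Trans. Amer. Math. Soc. 370 (2018).

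\bibitem{Sm} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).

\bibitem{Toda} H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, 1962.

\bibitem{Z1} Z.~Zhou, \emph{Symplectic fillings of asymptotically dynamically convex manifolds I}, J. Topol. 14 (2021).

\bibitem{Zring} Z.~Zhou, \emph{On the cohomology ring of symplectic fillings}, Algebr. Geom. Topol. 23 (2023).

\bibitem{Zint} Z.~Zhou, \emph{On the intersection form of fillings}, arXiv:2208.07018.

\end{thebibliography}

\end{document}
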